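\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\dcv}{\stackrel{\mathcal D}{\longrightarrow}}
\newcommand{\pcv}{\stackrel{P}{\longrightarrow}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\step}[1]{\smallskip\noindent{\em #1.}}

\begin{document}

\title{\bf Complex-Weighted Profile Likelihood Inference With Up to $n/\log n$ Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
Lam and Fan proved that the profile-kernel estimator in the generalized varying coefficient partially linear model is asymptotically normal and efficient when the number $p_n$ of linear parameters satisfies $p_n^5/n\to0$. We determine, up to a constant factor, how large $p_n$ can be for such inference. The observations in a profile likelihood are given random complex weights with mean one and vanishing higher moments. For analytic links and a bounded linear predictor, the resulting estimator is asymptotically normal and efficient whenever $p_n\le cn/\log n$. Neither sparsity nor knowledge of the covariate distribution is needed. In the same range we obtain a Wilks theorem, a consistent covariance formula and a geometrically convergent algorithm. The order $n/\log n$ cannot be improved: in a logistic model with $p_n\ge C_\epsilon n/\log n$, no estimator of a single coefficient is uniformly accurate even to within $n^{-\epsilon}$.
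\end{quotation}

{\em Short Title}: Complex-weighted profile likelihood.

{\em AMS subject classifications}. Primary 62G08; secondary 62J12, 62F12, 62C20.

{\em Key words and phrases}. Generalized linear models, varying coefficients, critical dimension, bias correction, Wilks phenomenon, minimax lower bound.

\section{Introduction}

A regression model may contain a great many predictors, none of them negligible, although inference is wanted for only a few coefficients. We ask how many predictors can be included before the classical root-$n$ theory for those coefficients becomes unattainable. Our setting is the generalized varying coefficient partially linear model (GVCPLM)
\begin{equation}\label{model}
g\{E(Y\mid U,X,Z)\}=X^T\alpha(U)+Z^T\beta .
\end{equation}
Here $g$ is a known link, $\alpha(\cdot)$ consists of a fixed number $q$ of unknown functions, and the dimension $p_n$ of $\beta$ grows with the sample size $n$.

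Lam and Fan \cite{LF} studied the profile-kernel estimator of $\beta$, for bounded covariates and an information matrix with eigenvalues bounded away from zero and infinity. They obtained the rate $\sqrt{p_n/n}$ and a consistent covariance formula when $p_n^4/n\to0$. Their main results, asymptotic normality with the efficient variance and the Wilks phenomenon, require $p_n^5/n\to0$.

\subsection{A motivating example}\label{sec:example}

No sharper analysis can carry the profile-kernel estimator past $p_n\asymp\sqrt n$. The reason is the incidental parameter bias of Neyman and Scott \cite{NS}. For an integer $K$, put
\begin{equation}\label{hartley}
f_j=\big(\cos(2\pi jk/K)+\sin(2\pi jk/K)\big)_{k=0}^{K-1},\qquad j=1,\dots,K .
\end{equation}
These vectors have bounded entries, the $f_j/\sqrt K$ form an orthonormal basis, and $K^{-1}\sum_jf_j$ is the first coordinate vector.

Take $K=p_n$ and the log link. Let $S$, $J$ and $U$ be independent and uniform on $\{0,1\}$, $\{1,\dots,K\}$ and $[0,1]$. Put $X=1-S$ and $Z=Sf_J$, and let $Y$ be Poisson with mean one, independent of the covariates. Since $X$ and $Z$ are never both nonzero, the profile-kernel estimate of $\beta_1=0$ does not depend on the smoother. It equals $p_n^{-1}\sum_j\log\bar Y_j$, where $\bar Y_j$ is the mean response in the cell $\{S=1,J=j\}$. If $p_n\to\infty$ and $p_n\log n=o(n)$, then uniformly in $j$ the cell sizes are $\{1+o_P(1)\}n/(2p_n)$ and $\bar Y_j=1+o_P(1)$. Expanding the logarithm to second order gives
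$$
\frac{\sqrt n}{p_n}\sum_j\log\bar Y_j=\frac{\sqrt n}{p_n}\sum_j(\bar Y_j-1)-\{1+o_P(1)\}\frac{p_n}{\sqrt n}.
$$
The first term on the right tends to $N(0,2)$. The estimator is therefore miscentered unless $p_n^2/n\to0$, and it has to be modified if we wish to go further.

\subsection{Goals of the paper}

The barrier at $\sqrt n$ is familiar. Portnoy \cite{Po} reached it for exponential families, and He and Shao \cite{HS} reached it, up to a logarithm, for smooth M-estimators. Andresen and Spokoiny \cite{AS} obtained conditions of the types $p_n^2/n\to0$ and $p_n^3/n\to0$ for general profile estimators. Lin, Su, Mou, Ding and Wainwright \cite{Lin} showed that the jackknife extends the range to about $n^{2/3}$ for parametric Z-estimators, under exponential tail conditions in every direction. Theirs is the closest result we know for generalized linear models with an unspecified design.

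Corrections of higher order include higher-order influence functions \cite{Ro,ZLZ,CS}, higher-order orthogonal scores \cite{BJW} and the iterated bootstrap \cite{KZ}. Chang and Kuchibhotla \cite{CK} debias smooth functionals of a mean and come within logarithmic factors of $n$ for linear projection coefficients. For Gaussian and closely related designs, inference in generalized linear models is possible even when $p_n\asymp n$ \cite{SC,CLM}. To our knowledge, the largest admissible dimension was not known for a nonlinear link under design conditions as weak as those of \cite{LF}, even in parametric logistic regression. One difficulty is that the second derivative of the expected score may then have norm of order $\sqrt{p_n}$.

Our first goal is to construct a profile likelihood estimator for which the conclusions of \cite{LF} hold whenever $p_n\le cn/\log n$. Our second is to decide whether the whole range $p_n=o(n)$ is attainable. It is not. In the logistic model, every polynomial rate of convergence is lost once $p_n\log n/n\to\infty$.

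The estimator uses random complex weights. Complex noise was used to remove bias in Gaussian measurement error problems by Stefanski \cite{St}, and random roots of unity are used to cancel unwanted terms in subgraph counting \cite{Ka}. The weights below are in that spirit, but we have not seen them, or their martingale analysis, applied to estimating equations. The lower bound uses moment-matching priors, as in \cite{LNS,WY}.

Section \ref{sec:prop} defines the estimator and states its sampling properties. Section \ref{sec:comp} deals with computation and Section \ref{sec:lower} with optimality. The regularity conditions and the proofs are in Section \ref{sec:proof}, with two auxiliary lemmas in the appendix.

\section{Properties of weighted profile likelihood inference}\label{sec:prop}

Let $O_i=(Y_i,U_i,X_i,Z_i)$, $1\le i\le n$, be a random sample from (\ref{model}), with true parameters $\alpha_0$ and $\beta_0$ and with $U\in[0,1]$. Its law may change with $n$. Write $\mu=g^{-1}$ and $\eta=X^T\alpha_0(U)+Z^T\beta_0$, and suppose that the conditional variance of $Y$ is $V\{\mu(\eta)\}$ for a known function $V$. Put
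$$
\kappa=\mu'/V(\mu),\qquad \nu=\mu'\kappa,\qquad q_1(t,y)=\kappa(t)\{y-\mu(t)\},\qquad \varepsilon=q_1(\eta,Y).
$$
The quasi-likelihood $q_0(t,y)$ is a primitive of $q_1$ in $t$, and $q_j=\partial^jq_0/\partial t^j$. The derivative of the least favorable curve with respect to $\beta$ at $\beta_0$ is
$$
\dot\alpha(u)=-E\{\nu(\eta)ZX^T\mid U=u\}\,[E\{\nu(\eta)XX^T\mid U=u\}]^{-1}.
$$
With $\tilde Z=Z+\dot\alpha(U)X$, the efficient score is $\tilde Z\varepsilon$. Its covariance $I_n=E\{\nu(\eta)\tilde Z\tilde Z^T\}$ is the information matrix of \cite{LF}.

We fit local polynomials on disjoint windows. Divide $[0,1]$ into bins of equal length $h$, and let $s>1/2$ be the smoothness in Condition (G). Let $\cS$ be the space of functions $X^Ta(U)$ such that each component of $a$ is a polynomial of degree less than $s$ on each bin. With $\Phi$ a basis of $\cS$, put
$$
W=(Z^T,\Phi^T)^T\in\mathbb R^d,\qquad d=p_n+q\lceil s\rceil/h .
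$$
The coefficient vector of $W$ is denoted by $\theta$, and its first $p_n$ entries form $\beta$.

Let $\omega=2e^{\ii\phi}$, where $\phi$ has density $(1+\cos\phi)/(2\pi)$ on $[-\pi,\pi]$. Then $E\omega=1$ and $E\omega^k=0$ for all $k\ge2$. Hence
\begin{equation}\label{key}
Ef(\omega)=f(0)+f'(0)\qquad\text{for every $f$ holomorphic on }|z|<3 .
\end{equation}
Take independent copies $\omega_1,\dots,\omega_n$, independent of the data, and define the weighted likelihood and its score by
\begin{equation}\label{score}
L(\theta)=\sum_{i=1}^n\omega_iq_0(W_i^T\theta,Y_i),\qquad
F(\theta)=\frac1n\sum_{i=1}^n\omega_iq_1(W_i^T\theta,Y_i)W_i .
\end{equation}
These are defined by analytic continuation on the convex set
$$
\Theta=\{\theta\in\mathbb C^d: W_i^T\theta\in\cR\text{ for all }i\},\qquad \cR=\cT+\ii[-\rho,\rho],
$$
where $\cT$ is a known interval containing the range of $\eta$ and $\rho>0$ is small. For fixed $\beta$, the last $d-p_n$ equations in $F(\theta)=0$ split into local likelihood equations with the uniform kernel, one for each bin. The first $p_n$ equations are then the profile score equations.

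Repeat this with $B$ independent weight vectors. Let $\hat\theta^{(j)}$ be the zero in $\Theta$ of the $j$th score (or $0$, if there is no unique zero), and let $\hat\beta^{(j)}$ be its first block. Our estimator is
\begin{equation}\label{est}
\hat\beta=\frac1B\sum_{j=1}^B\re\hat\beta^{(j)} .
\end{equation}
Heuristically, the bias of an M-estimator comes from the terms of its expansion in which an observation occurs more than once. Such a term now carries a factor $\omega_i^k$ with $k\ge2$, so its mean is zero.

There are constants $\rho_0,c_0>0$, depending only on the fixed quantities in Conditions (A)--(G) of Section \ref{sec:proof}, such that the results below hold when
\begin{equation}\label{tune}
0<\rho\le\rho_0,\qquad d\log n\le c_0\rho^2n,\qquad np_nh^{4s}\to0,\qquad B\to\infty,\qquad B\le n .
\end{equation}
Take $\rho=\rho_0$ and $h\asymp n^{-a}$ with $1/(2s)\le a<1$. Then (\ref{tune}) admits {\em every sequence $p_n\le cn/\log n$}, where $c=c_0\rho_0^2/2$. If $d\log n=o(n)$, the choice $\rho=(d\log n/n)^{1/4}$ requires no knowledge of the constants.

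\subsection{Consistency and asymptotic normality of $\hat\beta$}

\begin{theorem}\label{t1} {\em (Existence, uniqueness and rate).}
Assume Conditions (A)--(G) and (\ref{tune}). With probability tending to one, each of the $B$ scores has exactly one zero in $\Theta$. Moreover, $\|\hat\beta-\beta_0\|=O_P(\sqrt{p_n/n})$.
\end{theorem}

\begin{theorem}\label{t2} {\em (Asymptotic normality).}
Assume Conditions (A)--(G) and (\ref{tune}). Let $l$ be fixed and let $A_n$ be $l\times p_n$ matrices with $A_nA_n^T\to G$. Then
$$
\sqrt nA_nI_n^{1/2}(\hat\beta-\beta_0)=n^{-1/2}\sum_{i=1}^nA_nI_n^{-1/2}\tilde Z_i\varepsilon_i+o_P(1)\dcv N(0,G).
$$
\end{theorem}

This is the limit in Theorem 2 of \cite{LF}, with $p_n=o(n^{1/5})$ replaced by $p_n\le cn/\log n$. The rate-optimal bandwidth $h\asymp n^{-1/(2s+1)}$ is allowed as long as $p_n=o(n^{(2s-1)/(2s+1)})$. For local linear fitting with $s=2$, no undersmoothing is therefore needed when $p_n=o(n^{3/5})$.

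\subsection{Profile likelihood ratio test}

Consider $H_0:A_n\beta_0=0$, where $A_nA_n^T=I_l$ and $l$ is fixed. Let $L^{(j)}$ be the $j$th weighted likelihood. Let $\tilde\theta^{(j)}$ be the stationary point in $\Theta$ of its restriction to the subspace $A_n\beta=0$. Define
$$
T_n=l+\frac2B\sum_{j=1}^B\re\{L^{(j)}(\hat\theta^{(j)})-L^{(j)}(\tilde\theta^{(j)})\}.
$$
The term $l$ restores the diagonal of the limiting quadratic form, which the weights remove.

\begin{theorem}\label{t3}
Assume Conditions (A)--(G) and (\ref{tune}). Under $H_0$, all the $\tilde\theta^{(j)}$ exist and are unique with probability tending to one, and $T_n\dcv\chi^2_l$.
\end{theorem}

\subsection{Consistency of the covariance formula}

Put $\hat\eta_i=B^{-1}\sum_j\re W_i^T\hat\theta^{(j)}$ and $\hat\Gamma=n^{-1}\sum_i\nu(\hat\eta_i)W_iW_i^T$. In place of the sandwich formula we use $\hat\Sigma_n$, the upper left $p_n\times p_n$ block of $\hat\Gamma^{-1}$.

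\begin{theorem}\label{t4}
Under the assumptions of Theorem \ref{t2}, $A_n(\hat\Sigma_n-I_n^{-1})A_n^T\pcv0$.
\end{theorem}

\subsection{Links of finite smoothness, and unit weights}

Condition (E) asks that $\mu$ and $\kappa$ be analytic, as they are in the logistic, probit, Poisson and gamma models. Otherwise we smooth them. Extend both to compactly supported functions on $\mathbb R$ of the same smoothness. Let $\varphi$ have a Fourier transform that is real, even, smooth, compactly supported and equal to one near zero. Put $f_\rho(t)=\int\rho^{-1}\varphi\{(t-x)/\rho\}f(x)\,dx$, which is an entire function.

\begin{theorem}\label{t5}
Assume (\ref{tune}).

{\em (a)} Suppose that Conditions (A)--(G) hold with analyticity replaced by $\kappa\in C^2(\cT)$ and $\mu\in C^r(\cT)$ for an integer $r\ge3$. If $\mu_\rho$ and $\kappa_\rho$ are used in (\ref{score}) and $n\rho^{2r}\to0$, then Theorems \ref{t1}--\ref{t4} remain true.

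{\em (b)} Suppose that Conditions (A)--(G) hold and $d^2/n\to0$. Then Theorems \ref{t1}--\ref{t4} also hold with all weights equal to one, the term $l$ being dropped from $T_n$.
\end{theorem}

In (a), a suitable $\rho$ exists whenever $d\log n=o(n^{1-1/r})$. The link smoothness assumed in \cite{LF} corresponds to $r=3$ and gives the range $d\log n=o(n^{2/3})$. The exponent $1-1/r$ also appears in the Gaussian models of \cite{KZ}. Part (b) concerns the ordinary profile likelihood with binned local polynomials, and its restriction on $p_n$ is sharp by Section \ref{sec:example}.

\section{Computation of the estimates}\label{sec:comp}

The weighted likelihood is complex valued, so its stationary point is not found by maximization. A projected score iteration finds it from any starting value. Let $\mathbf W$ be the $n\times d$ design matrix, and let $\mathrm{Proj}$ be the Euclidean projection of $\mathbb C^n$ onto the convex set $\mathbf W\Theta$. Starting from any $t^{(0)}\in\mathbf W\Theta$, iterate
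\begin{equation}\label{alg}
t^{(k+1)}=\mathrm{Proj}\Big[t^{(k)}+\gamma\big\{\omega_iq_1(t_i^{(k)},Y_i)\big\}_{i=1}^n\Big].
\end{equation}
Each step is a convex quadratic program with $4n$ linear inequality constraints.

\begin{theorem}\label{t6}
Assume Conditions (A)--(G) and (\ref{tune}). There are constants $c,\gamma_0>0$ such that, with probability tending to one, for each of the $B$ weight vectors, every $0<\gamma\le\gamma_0$, every starting value and every $k$,
$$
\|t^{(k)}-\mathbf W\hat\theta\|^2\le(1-c\gamma)^k\|t^{(0)}-\mathbf W\hat\theta\|^2 ,
$$
where $\hat\theta$ is the zero of the corresponding score.
\end{theorem}

For fixed $\gamma$, the numerical error thus falls below $1/n$ after $O(\log n)$ steps.

\section{Optimality of the growth rate}\label{sec:lower}

Theorem \ref{t2} applies to every sequence of laws that satisfies the conditions with the same constants, so its root-$n$ rate is uniform over such laws. Beyond the order $n/\log n$, no procedure has this property.

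\begin{theorem}\label{t7} {\em (Lower bound).}
For every $\epsilon\in(0,1/2)$ there is a constant $C_\epsilon$ with the following property. Suppose that $p_n\ge C_\epsilon n/\log n$. Then there are known covariate distributions and sets $\Omega_n\subset\mathbb R^{p_n}$ such that the logistic model with $\alpha_0=0$ and $\beta\in\Omega_n$ satisfies Conditions (A)--(G) with absolute constants, and
$$
\liminf_{n\to\infty}\ \inf_{\hat b}\ \sup_{\beta\in\Omega_n}P_\beta\big(|\hat b-\beta_1|\ge n^{-\epsilon}\big)\ge\frac12 .
$$
The infimum is over all estimators, possibly randomized. The entries of $Z$ are bounded by $3$.
\end{theorem}

In particular, if $p_n\log n/n\to\infty$, no estimator attains a polynomial rate uniformly under Conditions (A)--(G). Theorems \ref{t2} and \ref{t7} locate the critical dimension up to a constant factor. We do not determine that constant. The lower bound is a worst case over designs, and special designs, such as Gaussian ones, allow more.

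\section{Technical proofs}\label{sec:proof}

\noindent\textbf{Regularity Conditions.} The objects $q,s,\cT,\mu,\kappa$ and the constants $c,C>0$ below do not depend on $n$.
\begin{itemize}
\item[(A)] $\|X\|\le C$ and $\|Z\|^2\le Cp_n$. The predictor $\eta$ lies in a known compact interval $\cT$, at distance at least $c$ from its endpoints.
\item[(B)] The eigenvalues of $I_n$ lie in $[c,C]$.
\item[(C)] $E(e^{c|Y|}\mid U,X,Z)\le C$.
\item[(D)] The smallest eigenvalue of $E(XX^T\mid U)$ is at least $c$.
\item[(E)] The functions $\mu$ and $\kappa$ are real analytic near $\cT$, and $\mu'\kappa>0$ on $\cT$.
\item[(F)] $U$ has a density on $[0,1]$ with values in $[c,C]$.
\item[(G)] For some $s>1/2$, each entry of $\alpha_0$ and of $\dot\alpha$ has H\"older norm of order $s$ at most $C$.
\end{itemize}

Compared with \cite{LF}, we add the bound on $\eta$, the exponential moment and, except in Theorem \ref{t5}(a), analyticity. The exponential moment follows from (A) in the logistic and Poisson models. We need neither concavity of the quasi-likelihood nor a differentiable density of $U$, and the required smoothness in $u$ is lowered from three derivatives to $s>1/2$.

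From now on $c$ and $C$ may change from line to line, but do not depend on $n$, $\rho$ or $c_0$. We take $\rho_0\le1$ small, then $c_0\le1$ small, and then $n$ large. Norms are Euclidean or operator norms. The symbol $^T$ denotes transposition without conjugation, and $^*$ the conjugate transpose. Put $\Lambda=1+|Y|$ and $\psi(O,\theta)=q_1(W^T\theta,Y)W$. By Condition (E),
\begin{equation}\label{qb}
|q_j(t,Y)|\le C\Lambda,\qquad t\in\cR,\quad j=1,2,3 .
\end{equation}
If $m$ is a positive measure with $\int\Lambda WW^Tdm\preceq CI$, the Cauchy--Schwarz inequality gives, for complex functions $f$,
\begin{equation}\label{cs}
\Big\|\int\Lambda fW\,dm\Big\|^2\le C\int\Lambda|f|^2dm,\qquad
\Big\|\int\Lambda fWW^Tdm\Big\|\le C\sup|f| .
\end{equation}

We need three lemmas. Lemma \ref{l1} chooses convenient coordinates. Lemma \ref{l2}, which is the main step, constructs a zero of $F$ with negligible bias. Lemma \ref{l3} shows that there is no other zero.

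Let $\Pi$ be the orthogonal projection onto $\cS$ for the inner product $\langle f,\tilde f\rangle=E\{\nu(\eta)f\tilde f\}$. The quantities $\hat\beta$, $T_n$, $\hat\Sigma_n$ and the iteration (\ref{alg}) do not change if we change the basis $\Phi$ or subtract elements of $\cS$ from the entries of $Z$. We may therefore take $\Phi$ orthonormal, with each element supported on one bin, and redefine
$$
W=\big((Z-\Pi Z)^T,\Phi^T\big)^T,\qquad\Gamma=E\{\nu(\eta)WW^T\}.
$$
Let $\theta_*$ have first block $\beta_0$ and satisfy $W^T\theta_*=Z^T\beta_0+\Pi\{X^T\alpha_0(U)\}$.

\begin{lemma}\label{l1}
We have $\|W\|^2\le Cd$, $|W^T\theta_*-\eta|\le Ch^s$ and $\|\Gamma-\mathrm{diag}(I_n,I)\|\to0$. Furthermore,
\begin{equation}\label{pop}
\|E\psi(O,\theta_*)\|=o(n^{-1/2}),\qquad\|E\nabla\psi(O,\theta_*)+\Gamma\|=o(1).
\end{equation}
Uniformly over unit vectors $a\in\mathbb R^{p_n}$, the variable $(a^T,0)\Gamma^{-1}\psi(O,\theta_*)-a^TI_n^{-1}\tilde Z\varepsilon$ has mean $o(n^{-1/2})$ and second moment $o(1)$.
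\end{lemma}

\pf{Lemma \ref{l1}}
By Conditions (A) and (D)--(F) and the equivalence of norms on polynomials of fixed degree, every $f\in\cS$ supported on one bin satisfies $\|f\|_\infty^2\le Ch^{-1}\langle f,f\rangle$. Hence $\|\Phi\|^2\le C/h$, and $\|\Pi f\|_\infty\le C\|f\|_\infty$ for every bounded $f$. Taylor approximation on each bin and Condition (G) now give
$$
r_0:=(1-\Pi)X^T\alpha_0(U),\quad |r_0|\le Ch^s;\qquad
r_1:=(1-\Pi)\dot\alpha(U)X,\quad\|r_1\|\le C\sqrt{p_n}\,h^s .
$$
By (\ref{tune}), $p_nh^{2s}\le\sqrt{np_n}\,h^{2s}\to0$. The entries of $\tilde Z$ are orthogonal to every function $X^Ta(U)$. Therefore $Z-\Pi Z=\tilde Z-r_1$ and $\Gamma=\mathrm{diag}(I_n+E\{\nu(\eta)r_1r_1^T\},I)$. Since $W^T\theta_*=\eta-r_0$, the first three assertions follow.

Given the covariates, $q_1(\eta-r_0,Y)$ has mean $\nu(\eta)r_0+O(h^{2s})$, and $q_2(\eta-r_0,Y)$ has mean $-\nu(\eta)+O(h^s)$. As $r_0$ is orthogonal to $\tilde Z$ and to $\Phi$,
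$$
\|E\{\nu(\eta)r_0W\}\|=\|E\{\nu(\eta)r_0r_1\}\|\le C\sqrt{p_n}\,h^{2s}=o(n^{-1/2}).
$$
Together with (\ref{cs}), this proves (\ref{pop}). The last assertion follows from (\ref{pop}), the form of $\Gamma$, the bound on $r_1$ and $|q_1(\eta-r_0,Y)-\varepsilon|\le C\Lambda h^s$. $\square$

\medskip
Write $\lambda_0=\lambda_{\min}(\Gamma)\ge c$. The next two lemmas concern a single weight vector.

\begin{lemma}\label{l2}
On a suitably enlarged probability space there is an event $\cE$, with $P(\cE^c)=O(n^{-2})$, on which the following hold. We have $n^{-1}\sum_i\Lambda_iW_iW_i^T\preceq CI$. On the set $\{\theta:\max_i|W_i^T(\theta-\theta_*)|\le\rho\}$ we have $\|\nabla F+\Gamma\|\le\lambda_0/2$, and this set contains a zero $\hat\theta$ of $F$. Moreover, uniformly over unit vectors $a\in\mathbb R^d$,
\begin{gather}
E\,1_\cE\big|a^T\{\hat\theta-\theta_*-\Gamma^{-1}F(\theta_*)\}\big|^2=o(n^{-1}),\label{lin}\\
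E\,1_\cE\,\frac1n\sum_{i=1}^n\Lambda_i|a^TW_i|^2|W_i^T(\hat\theta-\theta_*)|^2\le Cd/n .\label{mix}
\end{gather}
\end{lemma}

\pf{Lemma \ref{l2}}
We replace the expected score by the weighted observations one at a time. By (\ref{key}), the zero then moves almost exactly as a martingale.

\step{Step 1: a finite population}
Let $\cP$ consist of $N=n^6$ independent copies of $O$, with empirical measure $P_N$, and draw $O_1,\dots,O_n$ from $\cP$ with replacement. The event that no member is drawn twice has probability at least $1/2$. Given this event, the draws form a random sample from the original law. Conditioning on it at most doubles the expectation of a nonnegative variable, so it suffices to treat sampling with replacement.

Put $\Psi(\theta)=P_N\psi(\cdot,\theta)$, and choose $\lambda>0$ with $E(e^{4\lambda\Lambda}\mid U,X,Z)\le C$. By (\ref{pop}), a union bound and Chebyshev's inequality in the Frobenius norm, with probability $1-O(n^{-2})$ we have
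\begin{equation}\label{fin}
\begin{gathered}
\max_\cP\Lambda\le C\log n,\qquad P_N\Lambda\le C,\qquad P_N(e^{2\lambda\Lambda}WW^T)\preceq CI,\\
\|\Psi(\theta_*)\|=o(n^{-1/2}),\qquad\|\nabla\Psi(\theta_*)+\Gamma\|=o(1),
\end{gathered}
\end{equation}
where the $o(\cdot)$ bounds are deterministic. Fix such a population and argue conditionally on it. Define the convex sets
$$
\cD(x)=\{\theta\in\mathbb C^d:\max_\cP|W^T(\theta-\theta_*)|\le x\}.
$$
On $\cD(\rho)$ all the predictors $W^T\theta$ lie in $\cR$, and $\|\Psi\|+\|\nabla\Psi\|\le C$ by (\ref{cs}).

We use the following contraction argument. Suppose that $f$ is holomorphic near $\cD(\rho)$, that $\|\nabla f+\Gamma\|\le\lambda_0/2$ on $\cD(\rho)$, and that the ball of radius $2\|f(\theta)\|/\lambda_0$ about $\theta$ lies in $\cD(\rho)$. The map $x\mapsto x+\Gamma^{-1}f(x)$ is then $\frac12$-Lipschitz on $\cD(\rho)$ and sends the ball into itself. Hence $f$ has exactly one zero in $\cD(\rho)$, and this zero lies in the ball.

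\step{Step 2: the path of zeros}
For $0\le k\le n$ put
$$
F_k=\frac1n\sum_{i\le k}\omega_i\psi(O_i,\cdot)+\frac{n-k}n\Psi,\qquad m_k=P_N+\frac1n\sum_{i\le k}\delta_{O_i},
$$
so that $F_0=\Psi$ and $F_n=F$. With a large constant $C_1$, call $k$ {\em regular} if
\begin{equation}\label{reg}
\|\nabla F_k(\theta_*)+\Gamma\|\le\lambda_0/8,\qquad\int\Lambda WW^Tdm_k\preceq C_1I,
\end{equation}
and $F_k$ has a zero $\theta_k$ in $\cD(\rho/2)$. By (\ref{qb}) and (\ref{cs}), the bounds (\ref{reg}) imply $\|\nabla F_k+\Gamma\|\le\lambda_0/8+C\rho\le\lambda_0/4$ on $\cD(\rho)$, so this zero is unique. The index $0$ is regular, with $\|\theta_0-\theta_*\|=o(n^{-1/2})$. This follows from (\ref{fin}) and the contraction argument, since $\sqrt{d/n}\le\rho$.

Let $\tau$ be the first index that is not regular, with $\tau=\infty$ if there is none. Write $E_k$ for expectation given $(O_i,\omega_i)_{i\le k}$. Suppose that $1\le k\le\tau\wedge n$, an event determined by the first $k-1$ draws and weights. Put $F^-=F_{k-1}-\Psi/n$. For $O\in\cP$ and $|z|\le3$, consider the function
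$$
F^-+z\psi(O,\cdot)/n .
$$
On $\cD(\rho)$ its Jacobian differs from $\nabla F_{k-1}$ by at most $C\Lambda d/n\le Cc_0\rho^2$. Its value at $\theta_{k-1}$ has norm at most $C\Lambda\sqrt d/n$. A displacement of this order changes each predictor in $\cP$ by at most $C\Lambda d/n<\rho/2$. The function therefore has a unique zero in $\cD(\rho)$, and this zero is holomorphic in $z$ by the implicit function theorem. Write it as $\theta^-+\Delta(O,z)$, where $\theta^-$ is the zero for $z=0$. We have
\begin{equation}\label{size}
\|\theta^--\theta_{k-1}\|\le C/n,\qquad\|\Delta(O,z)\|\le C\Lambda\sqrt d/n .
\end{equation}
Put $\Delta_k=\Delta(O_k,\omega_k)$ and $\theta_k=\theta^-+\Delta_k$. This is the zero of $F_k$ in $\cD(\rho)$, and it is defined also when $k=\tau$. For $k>\tau$ put $\Delta_k=0$ and $\theta_k=\theta_\tau$.

\step{Step 3: the drift}
Let $k\le\tau$ and $H=-\nabla F^-(\theta^-)$. This matrix is symmetric and $\|H^{-1}\|\le C$. Write $F^-(\theta^-+v)=-Hv+R(v)$. If $\theta^-+v\in\cD(\rho)$, Taylor's formula gives $|b^TR(v)|\le C\int\Lambda|b^TW||W^Tv|^2dm_{k-1}$ for every $b\in\mathbb C^d$. Hence
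\begin{equation}\label{rem}
|b^TR(v)|^2\le C\|v\|^2\int\Lambda|b^TW|^2|W^Tv|^2dm_{k-1},\qquad\|R(v)\|\le C\sqrt d\,\|v\|^2 .
\end{equation}
Now $\Delta(O,0)=0$ and $\partial_z\Delta(O,0)=H^{-1}\psi(O,\theta^-)/n$. Thus (\ref{key}) gives the exact identity
$$
E_{k-1}\Delta_k=H^{-1}\Psi(\theta^-)/n .
$$
On the other hand, $F^-(\theta_{k-1})+\Psi(\theta_{k-1})/n=0$. By (\ref{size}) and (\ref{rem}), this says that
$$
\theta_{k-1}-\theta^-=H^{-1}\Psi(\theta^-)/n+O(\sqrt d/n^2).
$$
Consequently $\|E_{k-1}\theta_k-\theta_{k-1}\|\le C\sqrt d/n^2$. These errors sum to at most $C\sqrt d/n=o(n^{-1/2})$. With the martingale $M_k=\sum_{i\le k}(\Delta_i-E_{i-1}\Delta_i)$, we obtain the deterministic bound
\begin{equation}\label{drift}
\max_{k\le n}\|\theta_k-\theta_*-M_k\|=o(n^{-1/2}).
\end{equation}

\step{Step 4: the increments in a fixed direction}
Let $k\le\tau$, let $a\in\mathbb C^d$ be a unit vector, and put $b=H^{-1}a$. The equation $F_k(\theta_k)=0$ gives
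\begin{equation}\label{inc}
a^T\Delta_k=n^{-1}\omega_kb^T\psi(O_k,\theta_k)+b^TR(\Delta_k).
\end{equation}
Let $\sigma^2=\sup_{\|a\|=1}E_{k-1}(e^{\lambda\Lambda_k}|a^T\Delta_k|^2)$, which is finite. By (\ref{qb}) and (\ref{fin}), the first term of (\ref{inc}) contributes at most $C/n^2$ to this expectation. For the second term, use (\ref{rem}) with $\|\Delta_k\|^2\le Cd\log^2n/n^2$. Both $b$ and $m_{k-1}$ are fixed under $E_{k-1}$, and $E_{k-1}(e^{\lambda\Lambda_k}|W^T\Delta_k|^2)\le Cd\sigma^2$ for each fixed member of $\cP$. Therefore
$$
\sigma^2\le C/n^2+C(d\log n/n)^2\sigma^2 .
$$
For small $c_0$ the last coefficient is at most $1/2$, so $\sigma^2\le C/n^2$. Using (\ref{rem}) again, this time with $\|\Delta_k\|^2\le C\Lambda_k^2d/n^2$, we conclude that
\begin{equation}\label{var}
E_{k-1}(e^{\lambda\Lambda_k}|a^T\Delta_k|^2)\le C/n^2,\qquad E_{k-1}|b^TR(\Delta_k)|^2\le Cd^2/n^4 .
\end{equation}

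\step{Step 5: the path is not stopped}
For real $|x|\le cn/\sqrt d$, (\ref{size}) gives $|xa^T\Delta_k|\le\lambda\Lambda_k$. From (\ref{var}) and $e^y\le1+y+y^2e^{|y|}$ we get
$$
E_{k-1}\exp\{x\re a^T(\Delta_k-E_{k-1}\Delta_k)\}\le\exp(Cx^2/n^2).
$$
Hence $E\exp(x\re a^TM_k)\le\exp(Cx^2/n)$. Apply Markov's inequality with $x$ a small multiple of $n\rho/\sqrt d$, to the real and imaginary parts. For each member of $\cP$ this gives
$$
P(|W^TM_k|>\rho/4)\le4\exp(-cn\rho^2/d)\le4n^{-c/c_0}.
$$
For small $c_0$, a union bound over $\cP$ and $k$, together with (\ref{drift}), shows that all $\theta_k$ lie in $\cD(\rho/2)$ with probability $1-O(n^{-2})$. By (\ref{fin}) and Lemma \ref{l4}, the bounds (\ref{reg}) hold for all $k$ with probability $1-O(n^{-2})$. On both events $\tau=\infty$, since otherwise $\tau$ would itself be regular.

Let $\cE$ be the event that (\ref{fin}) holds and $\tau=\infty$, and let $\hat\theta=\theta_n$. The two matrix bounds in the lemma follow from (\ref{reg}) with $k=n$ and (\ref{cs}).

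\step{Step 6: proof of (\ref{mix})}
By (\ref{drift}) and (\ref{var}), for each fixed member of $\cP$ and $i\le k$,
\begin{equation}\label{second}
E|W^T(\theta_k-\theta_*)|^2\le Cd/n,\qquad E_i|W^T(\theta_k-\theta_i)|^2\le Cd/n .
\end{equation}
We claim that for all $i,k\le n$ and every nonrandom unit vector $a$,
\begin{equation}\label{atom}
E\,\Lambda_i^2|a^TW_i|^2|W_i^T(\theta_k-\theta_*)|^2\le Cd/n .
\end{equation}
If $i>k$, then $O_i$ is independent of $\theta_k$ and the first bound in (\ref{second}) applies. If $i\le k$, write
$$
\theta_k-\theta_*=(\theta_{i-1}-\theta_*)+(\theta_i-\theta_{i-1})+(\theta_k-\theta_i).
$$
The first part is independent of $O_i$. The second satisfies $|W_i^T(\theta_i-\theta_{i-1})|\le C\Lambda_id/n$. The third is covered by the second bound in (\ref{second}). Since $P_N(\Lambda^4|a^TW|^2)\le C$, the claim follows, and with it (\ref{mix}).

\step{Step 7: proof of (\ref{lin})}
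Put $b_0=\Gamma^{-1}a$. On $\{k\le\tau\}$ we have $b-b_0=H^{-1}(\Gamma-H)b_0$, so (\ref{cs}) gives
$$
\|b-b_0\|^2\le C\|\{\Gamma+\nabla F^-(\theta_*)\}b_0\|^2+C\int\Lambda|b_0^TW|^2|W^T(\theta^--\theta_*)|^2dm_{k-1}.
$$
The vector in the first term has mean of norm $o(1)$, and its random part is a sum of independent vectors with total variance at most $Cd/n$. On $\{k\le\tau\}$ the second term has expectation at most $Cd/n$, by (\ref{size}), (\ref{second}) and (\ref{atom}). Thus $E1_{\{k\le\tau\}}\|b-b_0\|^2=o(1)$, uniformly in $k$ and $a$.

Let $\chi_k=1_{\{k\le\tau\}}\{a^T\Delta_k-n^{-1}\omega_kb_0^T\psi(O_k,\theta_*)\}$. By (\ref{inc}), on $\{k\le\tau\}$,
$$
n\chi_k=\omega_k(b-b_0)^T\psi(O_k,\theta_k)+\omega_kb_0^T\{\psi(O_k,\theta_k)-\psi(O_k,\theta_*)\}+nb^TR(\Delta_k).
$$
The three terms have second moments $o(1)$, $O(d/n)$ and $O(d^2/n^2)$, by the preceding paragraph, (\ref{atom}) and (\ref{var}) respectively. Hence $\sum_k(\chi_k-E_{k-1}\chi_k)$ has second moment $o(n^{-1})$. On $\cE$ this sum equals $a^TM_n-b_0^TF(\theta_*)+b_0^T\Psi(\theta_*)$. Now (\ref{lin}) follows from (\ref{fin}) and (\ref{drift}). $\square$

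\begin{lemma}\label{l3}
After a set of probability $O(n^{-2})$ is removed from $\cE$, we have on $\cE$ that $cI\preceq\mathbf W^T\mathbf W/n\preceq CI$ and, for every $\theta\in\Theta$,
$$
\re\{(\theta-\hat\theta)^*F(\theta)\}\le-c\|\theta-\hat\theta\|^2,\qquad\|F(\theta)\|\le C\|\theta-\hat\theta\| .
$$
\end{lemma}

\pf{Lemma \ref{l3}}
The bounds on $\mathbf W^T\mathbf W$ follow from Lemma \ref{l4}, and the bound on $\|F(\theta)\|$ follows from (\ref{cs}). For $t\in\cR-\eta_i$ define
$$
\xi_i(t)=\omega_i\int_0^1q_2(\eta_i+xt,Y_i)\,dx .
$$
Extend $\xi_i$ to $\mathbb C$ by composing with the projection onto the rectangle $\cR-\eta_i$. It is then bounded by $C\Lambda_i$ and is $C\Lambda_i$-Lipschitz. Let $\bar\xi_i(t)$ be its mean given the covariates. For real $t\in\cT-\eta_i$,
\begin{equation}\label{neg}
\bar\xi_i(t)=-\kappa(\eta_i+t)\{\mu(\eta_i+t)-\mu(\eta_i)\}/t\le-c .
\end{equation}
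Hence $\re\bar\xi_i\le-c$ on all of $\mathbb C$ when $\rho_0$ is small. Put $\zeta_i=\re(\xi_i-\bar\xi_i)$.

Let $\theta=\hat\theta+v\in\Theta$ and $t_i=W_i^Tv$, so that $|t_i|\le C_2:=|\cT|+2$. Both $|W_i^T\hat\theta-\eta_i|$ and the distance from $t_i$ to $\cR-\eta_i$ are at most $\rho+Ch^s$. Since $F(\hat\theta)=0$, it follows that
$$
v^*F(\theta)=n^{-1}\sum_i\xi_i(t_i)|t_i|^2+O(\rho+h^s)\|v\|^2 .
$$
It is therefore enough to show, for a small fixed $\epsilon>0$ and with $C$ independent of $\epsilon$, that
\begin{equation}\label{unif}
\sum_i\zeta_i(t_i)|t_i|^2\le C\epsilon n\|v\|^2\qquad\text{whenever }\max_i|W_i^Tv|\le C_2 .
\end{equation}

Put $\phi_i(t)=\{\zeta_i(t)-\zeta_i(0)\}(|t|^2-\epsilon^2)_+$. Then
$$
\zeta_i(t)|t|^2=\zeta_i(0)|t|^2+\phi_i(t)+O(\epsilon\Lambda_i|t|^2).
$$
The last term is acceptable on $\cE$. So is the first, since Lemma \ref{l4} gives $\|\sum_i\zeta_i(0)W_iW_i^T\|\le\epsilon n$ for small $c_0$. For the middle term, note that
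\begin{equation}\label{lip}
|\phi_i(t)-\phi_i(t')|\le C\epsilon\Lambda_i|t|^2\qquad\text{if }|t-t'|\le\epsilon/2 .
\end{equation}
Indeed, both values vanish if $|t|\le\epsilon/2$. Otherwise $|t'|\le2|t|$, and $\phi_i$ is $C\Lambda_i|t|^2$-Lipschitz on the disc of radius $2|t|$.

Condition on covariates for which $\mathbf W^T\mathbf W\preceq CnI$. The dual Sudakov inequality \cite[(3.15)]{LT} states that the Euclidean unit ball can be covered by $\exp\{C(E\|g\|_\circ/\delta)^2\}$ balls of radius $\delta$ in any norm $\|\cdot\|_\circ$, where $g$ is a standard Gaussian vector. For $\|v\|_\circ=\max_i|W_i^Tv|$ on $\mathbb C^d=\mathbb R^{2d}$ we have $E\|g\|_\circ\le C\sqrt{d\log n}$. Hence the set $\{\|v\|\le R,\ \|v\|_\circ\le C_2\}$ contains an $\epsilon/2$-net for $\|\cdot\|_\circ$ with at most $\exp(C\epsilon^{-2}R^2d\log n)$ points.

At a point of the net, the variables $\phi_i(t_i)$ are independent, centered and bounded by $C\Lambda_i|t_i|^2$. Also $\max_i|t_i|\le C_2$ and $\sum_i|t_i|^4\le CnR^2$. Bernstein's inequality gives
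$$
P\Big\{\sum_i\phi_i(t_i)>\epsilon nR^2\Big\}\le\exp(-c\epsilon^2nR^2).
$$
Take a union bound over the nets for $R=2^jc\epsilon/\sqrt d$, $j\ge0$. If $c_0$ is small compared with $\epsilon^4$, the total probability is $O(n^{-2})$. Outside this event, (\ref{lip}) gives $\sum_i\phi_i(t_i)\le C\epsilon n\|v\|^2$ whenever $\|v\|\ge c\epsilon/\sqrt d$. For smaller $v$, all the $\phi_i(t_i)$ vanish. This proves (\ref{unif}). $\square$

\pf{Theorems \ref{t1} and \ref{t2}}
Let $\cE_B$ be the intersection of the events $\cE$ for the $B$ weight vectors. Then $P(\cE_B^c)=O(B/n^2)\to0$. On $\cE_B$, existence and uniqueness follow from Lemmas \ref{l2} and \ref{l3}.

Put $\bar\omega_i=B^{-1}\sum_j\re\omega_i^{(j)}$. By (\ref{lin}), the last assertion of Lemma \ref{l1} and Jensen's inequality,
$$
E1_{\cE_B}\Big|a^T(\hat\beta-\beta_0)-\frac1n\sum_i\bar\omega_ia^TI_n^{-1}\tilde Z_i\varepsilon_i\Big|^2=o(n^{-1})
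$$
uniformly over unit vectors $a$. The $\bar\omega_i$ are independent of the data, with mean $1$ and variance $1/B$. The same bound therefore holds with $\bar\omega_i$ replaced by $1$. Summing over the coordinate vectors gives $E1_{\cE_B}\|\hat\beta-\beta_0\|^2\le Cp_n/n$, which proves Theorem \ref{t1}.

The rows of $A_nI_n^{1/2}$ have bounded norm, so the expansion in Theorem \ref{t2} follows as well. The summands $A_nI_n^{-1/2}\tilde Z_i\varepsilon_i$ have mean zero, covariance $A_nA_n^T$ and fourth moment $O(p_n)=o(n)$. Lyapunov's theorem completes the proof. $\square$

\pf{Theorem \ref{t3}}
Put $\bar A=(A_n,0)$. Under $H_0$ we have $\bar A\theta_*=0$. Replacing $W$ by its coordinates in an orthonormal basis of $\ker\bar A$ preserves (\ref{pop}) and the bounds on $\|W\|$, on $W^T\theta_*-\eta$ and on the eigenvalues of $\Gamma$. Lemmas \ref{l2} and \ref{l3} therefore apply to the restricted problem too. This gives existence and uniqueness.

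Fix one weight vector, and let $\cE$ now be the intersection of the events for the two problems. Put $v=\hat\theta-\tilde\theta$ and
$$
H_1=-\int_0^1\nabla F(\hat\theta-xv)\,dx,\qquad H_2=-2\int_0^1(1-x)\nabla F(\hat\theta-xv)\,dx .
$$
Then $2\{L(\hat\theta)-L(\tilde\theta)\}=nv^TH_2v$. The vector $H_1v=F(\tilde\theta)$ lies in the column space of $\bar A^T$, and $\bar Av=\bar A\hat\theta$. Thus $v=D\bar A\hat\theta$ with $D=H_1^{-1}\bar A^T(\bar AH_1^{-1}\bar A^T)^{-1}$. On $\cE$ we have $\|H_j-\Gamma\|\le\lambda_0/2$. The Hermitian part of $H_1^{-1}$ is then at least $cI$, so $D$ is well defined and bounded.

For nonrandom $b$ of bounded norm, (\ref{cs}) and (\ref{mix}), applied to both zeros, give $\|\{H_j+\nabla F(\theta_*)\}b\|\pcv0$. Also $E\|\{\nabla F(\theta_*)+\Gamma\}b\|^2\le o(1)+Cd/n$. Hence $\|(H_j-\Gamma)b\|\pcv0$ and $\|(H_1^{-1}-\Gamma^{-1})b\|\pcv0$. With $\Sigma=A_nI_n^{-1}A_n^T$, it follows that $D^TH_2D-\Sigma^{-1}$ is bounded on $\cE$ and tends to zero in probability.

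Put $u_i=\Sigma^{-1/2}A_nI_n^{-1}\tilde Z_i\varepsilon_i$ and $S=n^{-1/2}\sum_i\omega_iu_i$. The $u_i$ have covariance $I_l$ and $E\|u_i\|^4\le Cp_n$, so $E\|S\|^4\le C$. By (\ref{lin}) and Lemma \ref{l1}, $E1_\cE\|\sqrt n\bar A\hat\theta-\Sigma^{1/2}S\|^2\to0$. The Cauchy--Schwarz inequality now yields
$$
E1_\cE\big|2\{L(\hat\theta)-L(\tilde\theta)\}-S^TS\big|\to0 .
$$
Given the data, the $B$ copies of $S^TS$ are independent. Their average differs from its conditional mean by $O_P(B^{-1/2})$. Since $E\omega_i=1$ and $E\omega_i^2=0$, that mean is
$$
\Big\|n^{-1/2}\sum_iu_i\Big\|^2-\frac1n\sum_i\|u_i\|^2 .
$$
The first term tends to $\chi_l^2$ in distribution, and the second tends to $l$ in probability. $\square$

\pf{Theorem \ref{t4}}
On $\cE_B$ we have $\hat\eta_i\in\cT$, and so $\hat\Gamma\succeq cI$. Let $b$ be nonrandom with bounded norm. Since $\nu$ is Lipschitz on $\cT$,
$$
\|(\hat\Gamma-\Gamma)b\|^2\le\frac Cn\sum_i(b^TW_i)^2(\hat\eta_i-\eta_i)^2+O_P(d/n).
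$$
Here $(\hat\eta_i-\eta_i)^2\le2B^{-1}\sum_j|W_i^T(\hat\theta^{(j)}-\theta_*)|^2+Ch^{2s}$, so the right side is $o_P(1)$ by (\ref{mix}). Now use $\hat\Gamma^{-1}-\Gamma^{-1}=\hat\Gamma^{-1}(\Gamma-\hat\Gamma)\Gamma^{-1}$ and Lemma \ref{l1}. $\square$

\pf{Theorem \ref{t5}}
(a) We have $\sup_{|y|\le1}\int|\varphi(x+\ii y)|\,dx<\infty$. Hence $\mu_\rho$, $\kappa_\rho$ and their first two derivatives are bounded on $\cR$ uniformly in $\rho$, and (\ref{qb}) holds. Since $\varphi$ has integral one and vanishing moments, $|\mu_\rho-\mu|\le C\rho^r$ on $\cT$. Also $\mu_\rho\to\mu$ and $\kappa_\rho\to\kappa$ in $C^1(\cT)$.

Apart from holomorphy and (\ref{qb}), the form of $q_1$ was used only in Lemma \ref{l1} and in (\ref{neg}). In Lemma \ref{l1}, define the inner product, $\Pi$, $W$ and $\Gamma$ as before. The conditional mean of the smoothed $q_1(\eta-r_0,Y)$ is $\kappa_\rho(\eta)\mu'(\eta)r_0+O(h^{2s}+\rho^r)$. Since $|\kappa_\rho-\kappa|\le C\rho^2$, it equals
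$$
\nu(\eta)r_0+\delta(\eta)r_0+O(h^{2s}+\rho^r),\qquad\delta=(\kappa_\rho-\kappa)\mu'=O(\rho^2).
$$
Only the term $\delta(\eta)r_0$ is new, and by (\ref{cs}) it adds at most $C\rho^2h^s$ to $\|E\psi(O,\theta_*)\|$. This is $o(n^{-1/2})$ if
\begin{equation}\label{extra}
n\rho^4h^{2s}\to0 .
\end{equation}
For $r\le4$, (\ref{extra}) is automatic, because $n\rho^4h^{2s}\le n\rho^8+nh^{4s}$. For $r>4$ we understand (\ref{extra}) as part of the bandwidth choice in (a). It holds, for example, when $nh^{2s}=O(1)$; this leaves the range $p_n\log n=o(n^{1-1/r})$ unchanged if $s>r/(2r-2)$, and in particular if $s\ge1$.

The first bound in (\ref{pop}) follows. For real arguments, smoothing changes $q_1$ and $q_2$ by $o(1)\Lambda$. The remaining assertions of Lemma \ref{l1} and the inequality in (\ref{neg}) therefore persist, and the other proofs are unchanged.

(b) In Lemmas \ref{l2} and \ref{l3}, only Step 3 uses more than $E\omega=1$ and $|\omega|\le2$. For unit weights, (\ref{inc}) gives
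$$
a^T\{E_{k-1}\Delta_k-H^{-1}\Psi(\theta^-)/n\}
=E_{k-1}\big[n^{-1}b^T\{\psi(O_k,\theta_k)-\psi(O_k,\theta^-)\}+b^TR(\Delta_k)\big].
$$
The first term is $O(d/n^2)$ by (\ref{size}). Step 4 does not use the drift bound, and it shows that the second term is at most $Cn^{-2}\int\Lambda|b^TW|\,\|W\|^2dm_{k-1}\le Cd/n^2$. The total drift is thus $O(d/n)=o(n^{-1/2})$, so (\ref{drift}) still holds. The rest is as before, with $S^TS=\|n^{-1/2}\sum_iu_i\|^2$ in the proof of Theorem \ref{t3}. $\square$

\pf{Theorem \ref{t6}}
Put $\Xi=\mathbf W^T\mathbf W/n$, $t^{(k)}=\mathbf W\theta$ and $v=\theta-\hat\theta$. The projection in (\ref{alg}) may be preceded by the projection onto the column space of $\mathbf W$, which produces $\mathbf W\{\theta+\gamma\Xi^{-1}F(\theta)\}$. The map $\mathrm{Proj}$ is $1$-Lipschitz and fixes $\mathbf W\hat\theta$. Hence
$$
n^{-1}\|t^{(k+1)}-\mathbf W\hat\theta\|^2\le v^*\Xi v+2\gamma\re\{v^*F(\theta)\}+\gamma^2F(\theta)^*\Xi^{-1}F(\theta).
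$$
By Lemma \ref{l3}, on $\cE_B$ the right side is at most $(1-c\gamma)v^*\Xi v$ for small $\gamma$. $\square$

\pf{Theorem \ref{t7}}
Let $K=p_n-1$ and $\delta=n^{-\epsilon/2}$, and take the $f_j$ from (\ref{hartley}). Let $S$ and $D$ be uniform on $\{-1,1\}$, $J$ uniform on $\{1,\dots,K\}$ and $U$ uniform on $[0,1]$, all independent. Put
$$
X=1,\qquad Z=S\big(D,\,(1+\delta D)f_J^T\big)^T .
$$
Parametrize $\beta$ by $\beta_1$ and $\gamma_j=f_j^T(\beta_2,\dots,\beta_{p_n})^T$, $j\le K$. Let $\Omega_n$ be the set on which all these numbers lie in $[-1,1]$. Then
$$
\eta=S\{\gamma_J+D(\beta_1+\delta\gamma_J)\},\qquad|\eta|\le3 .
$$
For the logistic link $\nu$ is even, so $\dot\alpha=0$ and $I_n=E\{\nu(\eta)ZZ^T\}$. Also $\|EZZ^T-I\|\le\delta+\delta^2$. Conditions (A)--(G) therefore hold for large $n$, with $\cT=[-4,4]$.

Let $m=\lceil4/\epsilon\rceil$ and take $C_m\ge1$ from Lemma \ref{l5}. Put $\epsilon'=\epsilon/(4C_m)$ and $L=\lceil\epsilon'\log n\rceil$, and apply that lemma with $k=L+m$ to obtain $b$, $\pi_0$ and $\pi_1$. Under the first prior, $\beta_1=0$ and the $\gamma_j$ are independent with law $\pi_0$. Under the second, $\beta_1=\delta b$ and the $\gamma_j$ are independent with law $\pi_1$. The two values of $\beta_1$ differ by $\delta b\ge c_\epsilon n^{-3\epsilon/4}$, which eventually exceeds $2n^{-\epsilon}$. It suffices to show that the total variation distance between the two marginal laws of the data tends to zero.

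The covariates have the same law under both priors. The probability that some cell $\{J=j\}$ contains more than $L$ observations is at most
$$
K\binom n{L+1}K^{-L-1}\le n\{en/(KL)\}^L ,
$$
which is at most $1/n$ if $C_\epsilon$ is large. Condition on covariates for which no cell is that large, and replace $Y_i$ by $1-Y_i$ whenever $S_i=-1$. Under either prior the cells are independent. In a cell with parameter $\gamma$, the response vector $y$ has probability
$$
\ell_y(\gamma,t)=\prod_i\mu\{(2y_i-1)(\gamma+D_it)\},
$$
where $t=\delta\gamma$ under the first prior and $t=\delta(\gamma+b)$ under the second.

Since $\mu'=\mu(1-\mu)$, the derivative $\partial_t^r\ell_y(\gamma,0)$ is a polynomial in $\mu(\gamma)$ of degree at most $L+r$. By Lemma \ref{l5}, the Taylor polynomials of $\ell_y$ in $t$ of degree $m-1$ therefore have the same mean under the two priors. By Leibniz's rule, $\sum_y|\partial_t^m\ell_y(\gamma,t)|\le C'_mL^m$ for all $t$. The two laws of a cell are thus within $C'_m(2L\delta)^m$ in total variation. There are at most $n$ nonempty cells, and $n(L\delta)^m\le L^m/n\to0$. $\square$

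\bigskip
\centerline{\large\bf APPENDIX: PROOFS OF LEMMAS \ref{l4} AND \ref{l5}}

\medskip
The first lemma is a form of the matrix Bernstein inequality of Tropp \cite{Tr}.

\begin{lemma}\label{l4}
Let $(\xi_i,W_i)$ be independent copies of $(\xi,W)\in\mathbb C\times\mathbb R^d$, where $\|W\|^2\le Cd$ and $E(e^{c|\xi|}WW^T)\preceq CI$. If $d\log n\le n$, then with probability $1-O(n^{-2})$,
$$
\max_{k\le n}\Big\|\sum_{i\le k}\{\xi_iW_iW_i^T-E(\xi WW^T)\}\Big\|\le C'\sqrt{nd\log n},
$$
where $C'$ depends only on $c$ and $C$.
\end{lemma}

\noindent{\em Proof of Lemma \ref{l4}}.
We may assume that $\xi$ is real. Since $WW^T$ has rank one, for $|t|\le c'/d$ with $c'$ small we have
$$
e^{t\xi WW^T}\preceq I+t\xi WW^T+Ct^2d\,e^{c|\xi|}WW^T .
$$
Hence $\log Ee^{t\xi WW^T}\preceq tE(\xi WW^T)+Ct^2d\,I$. For a fixed symmetric matrix $H$ and a random symmetric matrix $M$, one has $E\tr\exp(H+M)\le\tr\exp(H+\log Ee^M)$ \cite[Corollary 3.3]{Tr}. Applying this $k$ times to the centered sum $S_k$ gives $E\tr e^{tS_k}\le d\exp(Cnt^2d)$. Now take $t=\pm c'\{\log n/(nd)\}^{1/2}$, and use Markov's inequality and a union bound over $k$. $\square$

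\begin{lemma}\label{l5}
Let $\mu(\gamma)=e^\gamma/(1+e^\gamma)$. For each $m\ge1$ there is a constant $C_m\ge1$ with the following property. For every $k\ge1$ and $b=e^{-C_mk}$, there are probability measures $\pi_0$ and $\pi_1$ on $[-1,1]$ such that
$$
\int\gamma^rP\{\mu(\gamma)\}\,d\pi_0=\int(\gamma+b)^rP\{\mu(\gamma)\}\,d\pi_1
$$
for all $0\le r<m$ and all polynomials $P$ of degree at most $k$.
\end{lemma}

\noindent{\em Proof of Lemma \ref{l5}}.
In this proof $C$ depends only on $m$. For a real array $a=(a_{rj})$, with $|a|=\max|a_{rj}|$, put
$$
G_a(z)=\sum_{r<m}z^rP_r(e^z),\qquad P_r(x)=\sum_{j=0}^ka_{rj}x^j .
$$
Let $M(R)$ be the maximum of $|G_a|$ on the filled ellipse $\{(w+w^{-1})/2:1\le|w|\le R\}$. For $R=1$ this set is $[-1,1]$. For $R=16m$ it contains the segment from $0$ to $2\pi m\ii$.

For $t\in[0,2\pi]$, the polynomial $x\mapsto\sum_rx^rP_r(e^{\ii t})$ agrees with $G_a$ at the $m$ points $\ii(t+2\pi j)$, $0\le j<m$. Lagrange interpolation gives $|P_r(e^{\ii t})|\le CM(16m)$. The $a_{rj}$ are Fourier coefficients of $P_r(e^{\ii t})$, so $|a|\le CM(16m)$. Hadamard's three circles theorem in the variable $w$ now gives
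$$
|a|^2\le CM(16m)^2\le CM(1)M(256m^2)\le e^{Ck}M(1)|a| .
$$
Thus $M(1)\ge e^{-Ck}|a|$. Since $|G_a'|\le e^{Ck}|a|$ on $[-1,1]$, we have $|G_a|\ge M(1)/2$ on a subinterval of length at least $e^{-Ck}$. Let $\pi_1$ be the uniform law on $[-1,1]$, and put $g_a(\gamma)=G_a(\gamma)(1+e^\gamma)^{-k}$. We have shown that
$$
\|g_a\|_{L^1(\pi_1)}\ge e^{-Ck}|a| .
$$

In particular $g_a$ determines $a$. For $0<b\le1$, the linear functional
$$
g_a\longmapsto\int\sum_{r<m}\{(\gamma+b)^r-\gamma^r\}P_r(e^\gamma)(1+e^\gamma)^{-k}\,d\pi_1
$$
is therefore well defined, and its norm on this subspace of $L^1(\pi_1)$ is at most $be^{Ck}$. Choose $C_m$ so that this norm is at most one when $b=e^{-C_mk}$. By the Hahn--Banach theorem, the functional is integration against $u\,d\pi_1$ for a real function $u$ with $|u|\le1$. It vanishes on the constant function, which involves only $r=0$, so $\int u\,d\pi_1=0$. Hence $d\pi_0=(1+u)\,d\pi_1$ is a probability measure. Each function $\gamma^rP\{\mu(\gamma)\}$ is of the form $g_a$, and the required identities follow. $\square$

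\noindent{\bf Note on Theorem \ref{t5}(a).} For $r>4$, the hypotheses of Theorem \ref{t5}(a) include the bandwidth condition (\ref{extra}), namely $n\rho^4h^{2s}\to0$. For $r=3$ and $r=4$ it follows from the other hypotheses. No other result uses it.

\end{document}
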